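# Linked holomorphic tori and the symplectic classification of knot surgery four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the symplectic form of the Fintushel–Stern knot surgery conjecture for hyperbolic fibered knots: the symplectic deformation type of $E(n)_K$ determines the oriented knot $K$ up to mirror image. In particular, there are infinitely many inequivalent symplectic homotopy K3 surfaces with the same symplectic class, canonical class and Seiberg–Witten invariant. The proof uses a deformation invariant that records how pseudoholomorphic tori are linked, and a theorem recovering a pseudo-Anosov monodromy from the linking numbers of its periodic orbits.

## 1. Introduction

Two closed symplectic 4-manifolds $(X,\omega)$ and $(X',\omega')$ are *equivalent* if there is a diffeomorphism $\Psi:X\to X'$ such that $\Psi^*\omega'$ is joined to $\omega$ by a path of symplectic forms. The cohomology class may vary along the path.

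Fintushel and Stern [FS1] associate to a knot $K\subset S^3$ a manifold $X_K=E(n)_K$ homeomorphic to the elliptic surface $E(n)$. For $n=2$ it is a homotopy K3 surface. If $K$ is oriented and fibered, $X_K$ carries a symplectic form $\omega_K$. The Seiberg–Witten and Gromov invariants of $X_K$ see exactly the Alexander polynomial $\Delta_K$ [FS1, IP].

Fintushel and Stern conjectured that $E(2)_K$ determines $K$. One must allow mirror images [Akb], and there are further coincidences for composite knots [Aka]. Otherwise the problem is open; see [Do]. As far as I know, no two of these manifolds with the same Alexander polynomial have been distinguished, smoothly or symplectically.

The general situation is similar.

- McMullen–Taubes [MT], Smith [Sm] and Vidussi [Vi] found inequivalent symplectic forms on a fixed simply connected 4-manifold. These forms are distinguished by the divisibility of the canonical class or by its position among the basic classes.
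- Fintushel and Stern [FS2] distinguished homeomorphic symplectic manifolds with equal Seiberg–Witten invariants, but their examples are not simply connected.
- Some simply connected candidates have turned out to coincide [Yu]. The best known, the Horikawa surfaces, were recently shown to be diffeomorphic [AK] and even symplectomorphic [AAK].
- Exotic manifolds detected by skein lasagna modules have been announced (see [AP]). The examples discussed there are not symplectic.

Our main result is a complete classification for hyperbolic knots.

**Theorem A.** *Let $n\ge1$, and let $K,K'$ be oriented hyperbolic fibered knots in $S^3$. Then $(X_K,\omega_K)$ and $(X_{K'},\omega_{K'})$ are equivalent if and only if some homeomorphism of $S^3$, possibly orientation-reversing, carries the oriented knot $K$ to the oriented knot $K'$.*

**Corollary B.** *For each $n\ge2$ there are infinitely many pairwise inequivalent symplectic manifolds homeomorphic to $E(n)$, any two of which are related by a homeomorphism preserving $[\omega]$, $c_1$ and the Seiberg–Witten invariant.*

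To my knowledge, no simply connected pair with this property was known.

**Corollary C.** *Let $K$ be a hyperbolic fibered knot. The forms $\omega_K$ and $-\omega_K$ on $X_K$ are equivalent if and only if some homeomorphism of $(S^3,K)$ reverses the orientation of $K$.*

The position of the canonical class cannot detect this, since the set of basic classes is symmetric under $-1$.

We do not decide whether the manifolds of Corollary B are diffeomorphic. In particular we do not settle the question, emphasized in [Vi], of whether one smooth 4-manifold carries inequivalent forms with the same canonical class. Since there are only finitely many basic classes, Corollary B does show that at least one of the following holds:

1. Infinitely many smoothly distinct symplectic homotopy K3 surfaces have the same Seiberg–Witten invariant.
2. One smooth homotopy K3 surface carries infinitely many inequivalent symplectic forms with the same canonical class.

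**Method.** Taubes [Ta] counts embedded holomorphic tori. In §2 we retain the isotopy class of the link they form, and show that it has a canonical reduced form. In §4 we show that the reduced link of $X_K$ contains $S^1\times\gamma$ for the periodic orbits $\gamma$ of large odd period of the monodromy. This is a four-dimensional analogue of the unremovability theorem of Asimov and Franks [AF]. In §5 we reconstruct the monodromy from the linking numbers of these orbits. The link of periodic orbits was introduced by Birman and Williams [BW], and Park [Pa] has recently used their linking numbers to define knot invariants.

## 2. The reduced link of holomorphic tori

Let $(X,\omega)$ be a closed simply connected symplectic 4-manifold. Let $F\in H_2(X;\mathbb Z)$ be primitive, with $F\cdot F=c_1(F)=0$. Fix integers $1\le d_0<N$.

An oriented embedded torus in the class $dF$ has *degree* $d$. It is *low* if $1\le d\le d_0$, and *high* if $d_0<d\le N$ and $d$ is odd.

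A *signed link* is a finite set of disjoint low or high tori, each labelled by a sign, up to ambient isotopy. We allow two moves.

- **(T)** Delete two components of opposite signs that are isotopic, as oriented surfaces, in the complement of the other components.
- **(E)** Delete a low component whose homology class in the complement of the high components is divisible by $2$.

A link is *reduced* if no move applies.

**Lemma 2.1.** *Every signed link has a unique reduced form.*

*Proof.* By induction on the number of components, it suffices to show that the results of any two moves have a common further reduction.

Moves involving disjoint sets of components commute, because deleting components only enlarges complements. If (T) applies to both $\{A,B\}$ and $\{B,C\}$, then $A$ and $C$ have the same sign and are isotopic in the complement of the components other than $A,B,C$. So the two results are isotopic. Finally, suppose (T) applies to $\{A,B\}$ and (E) to $A$. Then (E) also applies to $B$, and deleting $A$ and then $B$ gives the result of (T). ∎

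For a tame almost complex structure $J$, a *$J$-torus* is a low or high embedded $J$-holomorphic torus. Distinct $J$-tori are disjoint by positivity of intersections. We use the standard compactness, transversality and orientation theory for simple curves [MS, Ta].

A $J$-torus $C$ has a normal Cauchy–Riemann operator $D_C$, which is real linear of index zero. For a finite connected cover $\tilde C\to C$, let $\mathcal K(\tilde C)$ be the kernel of the pulled-back operator. The normal bundle has degree zero and zeros count positively, so **a nonzero element of $\mathcal K(\tilde C)$ vanishes nowhere**. If $\mathcal K(C)=0$, then $C$ is *regular* and has its usual sign.

The next two lemmas are versions of results of Taubes [Ta]; compare also [We].

**Lemma 2.2.** *Suppose $J_i\to J$, and embedded $J_i$-holomorphic tori $C_i$ converge smoothly to a cover $\tilde C\to C$ of an embedded $J$-holomorphic torus. Then the deck group acts faithfully on $\mathcal K(\tilde C)$.*

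*Proof.* Write $C_i$ as the graph of a normal section $s_i\to0$ over $\tilde C$. Let $a$ be a deck transformation of order $k>1$. The sections $s_i$ and $a^*s_i$ solve the same first-order elliptic system, and they differ because $C_i$ is embedded. Their difference solves a linear system whose coefficients converge to those of the normal operator. After $L^2$-normalization, a subsequence converges to some $\xi\ne0$ in $\mathcal K(\tilde C)$ with $\sum_{j<k}(a^j)^*\xi=0$. Hence $a^*\xi\ne\xi$. ∎

**Lemma 2.3.** *For generic $J$ there are finitely many $J$-tori, all regular. Let $J_t$ be a generic path between two generic structures, tamed by a path $\omega_t$. Let $\mathcal M$ be the space of pairs $(t,C)$ with $C$ a $J_t$-torus.*

*(a) $\mathcal M$ is an oriented 1-manifold, and the sign of a regular torus is the sign of $dt$.*

*(b) Every sequence in $\mathcal M$ has a subsequence converging either in $\mathcal M$ or to a cover of even degree of a low torus. The high part of $\mathcal M$ is compact.*

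*Proof.* Transversality for simple curves gives (a). Since indices are even, it also shows that along the path every simple sphere has $c_1\ge1$ and every simple torus has $c_1\ge0$.

A Gromov limit of $J_t$-tori has arithmetic genus one and $c_1=0$. It is therefore an unbranched cover of a simple torus. The class of that torus is an integer multiple of $F$, so it is embedded by the adjunction formula.

Decompose $\mathcal K(\tilde C)$ according to the characters $\chi$ of the deck group. The summands are kernels of index-zero operators $D_\chi$. Here $D_\chi$ is $D_C$ tensored over $\mathbb R$ with a flat real line bundle if $\chi^2=1$, and with a flat complex line bundle otherwise. In the second case $D_\chi$ is complex linear.

Variations of $J$ that vanish along $C$ add an arbitrary real zeroth-order term $A$ to $D_C$. If $0\ne\xi\in\ker D_\chi$, then $A\mapsto A\xi$ is pointwise surjective. In the real case this holds because $\xi$ vanishes nowhere. In the complex case the real and imaginary parts of $\xi$ are independent in $\mathcal K(\tilde C)$, and hence pointwise independent.

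So the universal space of triples $(J,C,[\xi])$, with $[\xi]$ a real or complex line in $\ker D_\chi$, is cut out transversally. Its projection to the space of $J$ has index $-1$ in the real case and $-2$ in the complex case. By Sard–Smale, no $D_\chi$ has kernel for generic $J$, and only real characters contribute along a generic path.

Lemma 2.2 now excludes multiply covered limits for generic $J$, which gives finiteness. Along the path it allows only deck groups of exponent two, which gives (b). ∎

**Theorem 2.4.** *The reduced form $\mathcal L(X,\omega)$ of the signed link of $J$-tori is independent of the generic $J$, and is unchanged by deformation of $\omega$.*

*Proof.* Take $J_t$ and $\mathcal M$ as above. Outside a compact subset of $\mathcal M$, each $(t,C)$ satisfies the condition of (E) with respect to the high $J_t$-tori. Otherwise a sequence of exceptions would converge to an even cover of a low $J_{t_\infty}$-torus $C_\infty$. By compactness of the high part, a thin neighborhood of $C_\infty$ misses all high $J_t$-tori for $t$ near $t_\infty$. In that neighborhood the exceptions are even multiples of $[C_\infty]$, a contradiction.

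Choose a compact 1-dimensional submanifold $\mathcal M_0\subset\mathcal M$ that is a neighborhood of this compact subset, of the high part, and of the fibers over $t=0,1$. The tori at its new boundary points can be deleted by (E).

At a critical point of $t$, the tangent vector to $\mathcal M$ is a nonzero element of $\mathcal K(C)$, so it vanishes nowhere. The tori parametrized by a short arc around that point are thus pairwise disjoint. Cover $\mathcal M_0$ by finitely many arcs on each of which either the tori are pairwise disjoint or $dt\ne0$. By compactness, if $\tilde t$ is sufficiently $C^1$-close to $t$, each level set of $\tilde t$ still consists of disjoint tori. Likewise (E) still applies at the new boundary points.

Choose such a $\tilde t$ that is Morse, agrees with $t$ near the levels $0,1$, and takes distinct values at its critical points and the new boundary points. Give the tori the sign of $d\tilde t$. As the level rises, the signed link changes by isotopies, by (T) or its inverse at critical points, and by (E) or its inverse at the new boundary points. Lemma 2.1 finishes the proof. ∎

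The invariant depends on $F,d_0,N$, and is natural under diffeomorphisms.

## 3. Periodic orbits of the monodromy

Let $K$ be an oriented hyperbolic fibered knot, and $Y=S^3\setminus K$. Then $Y$ is the mapping torus of a pseudo-Anosov map $f$ of a closed oriented surface $\Sigma$, with a fixed point $\infty$ removed. The surface has a singular flat metric in which $f$ has derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$, with $\lambda>1$. The *special points* are $\infty$ and the singularities. Those other than $\infty$ have at least three prongs.

We use the following standard facts [FLP].

- The invariant foliations are uniquely ergodic, and half-leaves issuing from periodic points are dense.
- Given an arc in a leaf of one foliation, every sufficiently long arc in a leaf of the other meets it.
- There is a Markov partition with primitive transition matrix. In particular, points of odd period are dense.

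An *orbit* is a periodic orbit of $f$ other than $\infty$. We regard it both as a finite subset of $\Sigma$ and as an oriented knot in $Y$. It is *singular* if it consists of singularities, and *regular* otherwise. Its period is $|\gamma|=\operatorname{lk}(\gamma,K)$. The *index* of a regular orbit is $-1$ if its return map has positive eigenvalues, and $+1$ otherwise.

Fix $d_0\ge1$ such that $f^{d_0}$ fixes all special points and all their prongs. Put
$$\mathcal O=\{\text{orbits of odd period greater than }d_0\}.$$
These orbits are regular.

A rational chain $c=\sum a_i\gamma_i$ is *balanced* if $\sum a_i|\gamma_i|=0$. Such a chain bounds in $Y$, so $\operatorname{lk}(c,\cdot)$ vanishes on loops close to $K$.

Let $\gamma$ be a regular orbit. A *homoclinic trajectory* $h$ is a nonperiodic trajectory of $f$ asymptotic to $\gamma$ in both directions. For all large $\nu$ in one residue class modulo $|\gamma|$, there is a unique orbit $h[\nu]$ of period $\nu$ that follows $h$ once and otherwise stays near $\gamma$. More generally, homoclinic trajectories can be concatenated into closed flow lines by inserting long passes near $\gamma$. This is the usual Birkhoff–Smale construction.

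### Generating the fundamental group

Let $p\in\gamma$. Let $U$ be an unstable half-leaf at $p$, and $V$ a stable half-leaf at $f^{-1}p$. Their period $P$ is $|\gamma|$ or $2|\gamma|$, according as the index of $\gamma$ is $-1$ or $+1$.

For $x\in U\cap V$, let $w_x$ be the loop that runs from $p$ to $x$ along $U$, then to $f^{-1}p$ along $V$, and then back to $p$ along the flow for time one. If $h$ is the trajectory of $x$, then $h[kP+1]$ is freely homotopic to $w_x\gamma^{kP/|\gamma|}$ for large $k$. This holds in the complement of any fixed finite set of other orbits.

**Lemma 3.1.** *Let $L$ be a finite set of orbits.*

*(a) If $\gamma\notin L$, the loops $w_x$ generate $\pi_1(Y\setminus L,p)$.*

*(b) In any finite quotient of $\pi_1(Y\setminus L)$, every conjugacy class is represented by infinitely many orbits.*

Part (b) is a weak form of McMullen's Chebotarev theorem [Mc].

*Proof.* (a) Approximate a loop in the punctured fiber by a staircase of unstable and stable segments. By density, these segments can be moved slightly into $U$ and $V$. The resulting loop is a product of loops $w_xw_y^{-1}$. Thus the $w_x$ generate a subgroup containing the fiber group, and each has degree one over the circle.

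(b) Choose a regular $\gamma\notin L$. For large $k_1,\dots,k_r$, the word
$$w_{x_1}\gamma^{k_1P/|\gamma|}\cdots w_{x_r}\gamma^{k_rP/|\gamma|}$$
is represented by a closed flow line. This flow line is not multiply covered if $k_1$ is much larger than the other $k_i$. Take all $k_i$ divisible by the order of the quotient, and note that the $w_x$ generate the quotient as a semigroup. ∎

The group $H_1(Y\setminus L)$ is free, with coordinates $|\cdot|$ and $\operatorname{lk}(\cdot,\delta)$ for $\delta\in L$. By (b), orbits realize any prescribed residues of these coordinates. In particular:

**(3.1)** *The functions $|\cdot|$ and $\operatorname{lk}(\cdot,\delta)$, $\delta\in L$, are linearly independent on $\mathcal O\setminus L$ modulo $2$, and hence over $\mathbb Q$.*

### Linking numbers count visits

The following construction is due to Fried [Fr]. Suppose
$$f^jx=x,\qquad f^ky=y,\qquad f^jv=w,\qquad f^kw=v.$$
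Write $[x]_j$ for the closed flow line of length $j$ through $x$. The chain $c=[v]_{j+k}-[x]_j-[y]_k$ is balanced.

Choose arcs $\alpha$ from $x$ to $v$ and $\alpha'$ from $y$ to $w$, avoiding special points. The arcs $\alpha,f^k\alpha',\alpha',f^j\alpha$ form a loop through $x,v,y,w$. Flowing $\alpha$ for time $j$ and $\alpha'$ for time $k$ sweeps out a homology, tangent to the flow, between $c$ and this loop, suitably oriented. If the loop bounds an embedded disc $Q\subset\Sigma\setminus\{\infty\}$, it follows that
$$\operatorname{lk}(c,\delta)=\pm\#(\delta\cap Q)\tag{3.2}$$
for every orbit $\delta$ missing $\alpha\cup\alpha'$. The sign depends only on the cyclic order of $x,v,y,w$ on $\partial Q$.

**Lemma 3.2.** *Every nonspecial point $z$ lies inside arbitrarily small such quadrilaterals $Q$, with $c$ supported in $\mathcal O$. The interiors of $\alpha,\alpha'$ can be chosen to miss any given countable set.*

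*Proof.* In a small flat chart centered at $z$, choose $x=(x_1,x_2)$ and $y=(y_1,y_2)$ in opposite open quadrants, on orbits in $\mathcal O$. Let $j$ be a large even multiple of the period of $x$, and $k$ a large odd multiple of the period of $y$.

The maps $f^j$ and $f^k$ are affine on thin vertical strips through $x$ and $y$. Solving the affine equations gives $v$ near $(x_1,y_2)$ and $w$ near $(y_1,x_2)$. The period of $v$ divides the odd number $j+k$. It tends to infinity with $j,k$, because $(x_1,y_2)$ is not periodic.

Take $\alpha,\alpha'$ to be nearly straight circular arcs missing the countable set. Then $Q$ is close to the rectangle with opposite corners $x,y$. ∎

## 4. The reduced link of $X_K$

We recall the construction [FS1, Go]. Let $\pi:E(n)\to S^2$ be an elliptic fibration with a section and only nodal singular fibers. Let $W$ be the complement of a fibered neighborhood of a regular fiber. It is simply connected. Deform a Kähler form, keeping the fibers symplectic, so that it is a product near $\partial W$, is still Kähler near the nodal fibers, and gives the fibers area one.

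Write the exterior $E_K$ of $K$ as the mapping torus of an area-preserving monodromy equal to the identity near the boundary. It carries a closed 1-form $dt$ and a closed 2-form $\beta$ induced by the area form. Then
$$X_K=W\cup(S^1\times E_K),\qquad \omega_K=d\theta\wedge dt+\beta\ \text{ on }S^1\times E_K.$$
The tori $S^1\times\text{meridian}$ are glued to elliptic fibers, and the longitude to the boundary of the section.

The equivalence class is independent of the choices. Indeed, the area-preserving monodromies form a connected space by Moser's argument, and the monodromy of $\pi$ realizes every oriented change of basis of the fiber.

The fiber class $F$ is primitive, and $S^1\times\gamma$ represents $|\gamma|F$. Moreover
$$-c_1(X_K,\omega_K)=(n-2+2\operatorname{genus}K)\,\mathrm{PD}(F).\tag{4.1}$$

Let $C\subset X_K$ be an oriented torus, and let $Z$ be a 2-cycle in its complement with $Z=\partial B$ in $X_K$. Define
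$$\operatorname{Lk}(Z,C)=[B\cap C]\in H_1(C).$$
This is independent of $B$ because $H_3(X_K)=0$. It depends only on the class of $Z$ in $H_2(X_K\setminus C)$. With suitable orientation conventions, a balanced chain $c$ not involving $\gamma$ satisfies
$$\operatorname{Lk}(S^1\times c,\ S^1\times\gamma)=\operatorname{lk}(c,\gamma)\,[S^1].\tag{4.2}$$

**Proposition 4.1.** *For all large $N$, the high components of $\mathcal L(X_K,\omega_K)$ form the link*
$$\{S^1\times\gamma:\ \gamma\in\mathcal O,\ |\gamma|\le N\},$$
*and the sign of $S^1\times\gamma$ is the index of $\gamma$.*

*Proof.* **Step 1: smoothing the monodromy.** We slow down $f$ near the special points, following Katok [Kat]. Near such a point, $f$ is an isometry composed with the time-one map of the Hamiltonian $H=\frac12(\log\lambda)\,r^2\sin2\vartheta$, in flat polar coordinates. Replace $H$ by $\chi(r)H$, where $\chi$ is nondecreasing, vanishes near $0$, and equals $1$ outside a very small disc.

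The new map is a rigid rotation where $\chi=0$. It is therefore smooth and area-preserving once the angle is rescaled to have period $2\pi$. Where $\chi>0$, the new flow changes $\vartheta$ strictly monotonically within each sector, and $r$ strictly monotonically on each prong.

Each iterate changes $r$ by at most a factor $\lambda$. So if the discs are small enough in terms of $N$, a periodic orbit of period at most $N$ that meets a modified region stays in the polar charts. By monotonicity it lies in $\{\chi=0\}$. On that set the $d_0$-th iterate and its derivative are the identity. All other orbits of period at most $N$ are the regular orbits of $f$.

Remove a smaller disc around $\infty$ and insert a twisting collar, to obtain the monodromy of $K$ relative to the boundary. In the collar, with all angles of period one,
$$\beta=dr\wedge(d\phi-\rho(r)\,dt),$$
where $\rho$ goes from a constant $\rho_0\in\frac1{d_0}\mathbb Z$ to $0$. Replace this form by
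$$\beta=dr\wedge(d\phi-\rho(r)\,dt-\sigma(r)\,d\theta).$$
Here we choose the path $(\rho,\sigma)$ to equal $(\rho_0,0)$ on an initial interval, to equal $(0,0)$ on a final interval, and to avoid $\mathbb Q^2$ in between. Two segments of irrational slope will do; if $\rho_0=0$, use the constant path. The form $d\theta\wedge dt+\beta$ is symplectic for every path, so this change is a deformation of $\omega_K$.

**Step 2: a holomorphic foliation.** Extend $\beta$ over $W$ as the pullback of an area form under $\pi$. Away from the nodes, $\ker\beta$ is a foliation with symplectic leaves. Choose a tame $J_0$ that preserves it and equals the complex structure near the nodal fibers.

Then $\beta(v,J_0v)\ge0$, with equality only on $\ker\beta$. Since $\beta(F)=0$, every connected $J_0$-curve in a class $dF$ lies in a compact leaf or a nodal fiber. The compact leaves of degree at most $N$ are:

1. the tori $S^1\times\gamma$, with $\gamma$ regular;
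2. tori in a thin tube around $S^1\times s$, for a singular orbit $s$;
3. fibers in $W$, and tori $S^1\times(\text{curve close to }K)$.

A leaf of type 2 or 3 has finite linear holonomy. Its holonomy cover represents $dF$ for some $d$ dividing $d_0$.

Let $\nabla$ be the flat connection on the normal bundle of a compact leaf $C$ given by linear holonomy. Nearby leaves are holomorphic, so local parallel sections solve $D_C\xi=0$. Hence $D_C=\nabla^{0,1}$. The connection preserves $\beta$, so flatness and Stokes' theorem give
$$\int_{\tilde C}\beta(\nabla\xi\wedge\nabla\xi)=0$$
for any section $\xi$ on a finite cover. If $D_C\xi=0$, the integrand is a positive multiple of $|\nabla\xi|^2$. Thus $\mathcal K(\tilde C)$ is the space of parallel sections.

It follows that $\mathcal K(\tilde C)=0$ for all covers of leaves of type 1. For types 2 and 3, the deck group can act faithfully on $\mathcal K(\tilde C)$ only if $\tilde C$ is a quotient of the holonomy cover.

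We also use the standard sign computation [IP]: the torus over a nondegenerate periodic orbit with linearized return map $A$ has sign $\operatorname{sign}\det(1-A)$, the fixed point index.

**Step 3: perturbation.** We first remove the nodal fibers, as in Lee–Parker [LP]. A neighborhood of a nodal fiber carries an exact, nowhere vanishing holomorphic 2-form $\Omega$. There, rotate $J_0$ slightly towards $\operatorname{Re}\Omega$ in the sphere of orthogonal almost complex structures, using a cutoff. On a fixed smaller neighborhood the result is tamed by the exact form $\operatorname{Re}\Omega$, so that neighborhood contains no closed curves. Taming is an open condition, so there are generic $J_i\to J_0$ with this property.

By Gromov compactness, Lemma 2.2 and the implicit function theorem, the $J_i$-tori for large $i$ are:

- one torus $C_\gamma$ close to $S^1\times\gamma$ for each regular orbit of low or high period, with sign the index of $\gamma$;
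- some *low* tori close to covers of leaves of types 2 and 3.

Call a $J_i$-torus an *$s$-torus* if it has degree $|s|$ and lies in the tube of the singular orbit $s$. The $J_0$-curves of that degree in the tube form an isolated compact set of simple curves. The signed count of $s$-tori can therefore be computed with any small perturbation that makes them regular.

Use a small Hamiltonian perturbation of the monodromy that makes the fixed points of its $|s|$-th iterate near $s$ nondegenerate. By Step 2, the count is the fixed point index of $f^{|s|}$ at a point of $s$. With $k\ge3$ prongs this index is $1-k$ or $1$. So **the signed count of $s$-tori is nonzero**.

**Step 4: no high torus cancels.** Let $L$ be the set of orbits of period at most $d_0$. Take $N$ so large that the independence (3.1) already holds on the high orbits.

Let $F_0$ be a fiber in $W$. For a low $J_i$-torus $C$ of degree $d$, define a function $\ell_C$ on the high orbits by
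$$\operatorname{Lk}(C-dF_0,\ C_\gamma)=\ell_C(\gamma)\,[S^1].$$
If $C=C_\delta$, then $\ell_C=\operatorname{lk}(\delta,\cdot)$. If $C$ is in the tube of $s$, then $\ell_C=(d/|s|)\operatorname{lk}(s,\cdot)$. For type 3, $\ell_C$ is a multiple of $|\cdot|$.

Thus the function of an $s$-torus takes an odd value, and differs from the function of every low torus that is not an $s$-torus. As long as all high components are present, an $s$-torus cannot be deleted by (E), and (T) can pair it only with another $s$-torus. Their signed count is nonzero, so at least one $s$-torus remains for every $s$.

Suppose some reduction deletes high components, and consider the first move that does so. It is a move (T) on a pair $C_\gamma,C_\delta$. These tori are isotopic in the complement of an $s$-torus for each $s$. By (4.2),
$$|\gamma|=|\delta|,\qquad \operatorname{lk}(\gamma,s)=\operatorname{lk}(\delta,s)\ \text{ for all singular orbits }s.$$
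So $\gamma$ and $\delta$ are homologous in the complement of the singular orbits in $Y$. The index of a regular orbit is determined by the value on it of $w_1$ of the unstable line field, which is defined on that complement. Hence $C_\gamma$ and $C_\delta$ have the same sign, a contradiction. ∎

## 5. Linking numbers determine the monodromy

Let $K,K'$ be oriented hyperbolic fibered knots of genus at least two, and choose $d_0$ suitable for both. Primes denote objects associated with $K'$.

**Theorem 5.1.** *Let $b:\mathcal O\to\mathcal O'$ be a bijection preserving periods and indices. Suppose there are $e=\pm1$ and $\kappa\in\mathbb Q$ such that*
$$\operatorname{lk}(b\gamma,b\delta)=e\operatorname{lk}(\gamma,\delta)+\kappa|\gamma||\delta|\qquad(\gamma\ne\delta).\tag{5.1}$$
*Then there are a homeomorphism $g:(\Sigma,\infty)\to(\Sigma',\infty')$ and a sign $\tau$ such that*
$$gfg^{-1}=(f')^\tau,\qquad g(\gamma)=b\gamma\ \text{ for all }\gamma\in\mathcal O,\qquad \deg g=e\tau.$$

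*Proof.* The flat metric makes $\Sigma$ a Riemann surface of genus at least two. Only finitely many points are fixed by a nontrivial conformal automorphism. Choose $\gamma\in\mathcal O$ and a point $p\in\gamma$ that is not one of them. Put $\gamma'=b\gamma$, and choose $p'\in\gamma'$.

We will recover the homoclinic points of $\gamma$, then their order along the stable and unstable leaves, and finally the surface.

### Step 1: homoclinic trajectories

Let $\delta_k$ be distinct orbits. Write $\delta_k\to h_1+\dots+h_r$ if their counting measures converge, on compact subsets of $\Sigma\setminus\gamma$, to the sum of the counting measures of the homoclinic trajectories $h_i$. For $r=1$ this means that eventually $\delta_k=h_1[|\delta_k|]$.

Call the sequence *bounded* if, for every balanced chain $c$ in $\mathcal O\setminus\{\gamma\}$, the numbers
$$\operatorname{lk}(c,\delta_k)-\frac{|\delta_k|}{|\gamma|}\operatorname{lk}(c,\gamma)$$
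are bounded for large $k$. The sequences $h[\nu]$ are bounded, and $b$ preserves boundedness by (5.1).

*Claim. A bounded sequence has a subsequence converging to some $h_1+\dots+h_r$ with $r\ge1$.*

Let $A$ be the union of $\gamma$ and the special points. By Lemma 3.2, any compact subset of $\Sigma\setminus A$ is covered by finitely many quadrilaterals missing $A$. By (3.2), it contains a bounded number of points of $\delta_k$. So along a subsequence the counting measures converge on $\Sigma\setminus A$ to a locally finite, integer-valued, $f$-invariant measure.

This measure has no periodic atom, since a long orbit passing very close to a periodic point has many points near it. Take a small neighborhood of $A$. Every trajectory not in $A$ leaves it, and every half-trajectory staying in it is asymptotic to $A$. Hence the limit is a nonempty finite sum of trajectories asymptotic to $A$ in both directions. The orbit $\delta_k$ follows these trajectories, and between them makes passes near orbits in $A$ whose lengths tend to infinity.

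By (3.1), there is a balanced $c$ in $\mathcal O\setminus\{\gamma\}$ with $\operatorname{lk}(c,\gamma)=1$ and $\operatorname{lk}(c,s)=0$ for all singular $s$. The class $\operatorname{lk}(c,\cdot)$ vanishes on loops near the singular orbits and near $K$. Therefore
$$\operatorname{lk}(c,\delta_k)=t_k/|\gamma|+O(1),$$
where $t_k$ is the total length of the passes near $\gamma$. Boundedness gives $|\delta_k|-t_k=O(1)$. So all passes are near $\gamma$, which proves the claim.

Let $\mathcal C$ be the space of balanced chains $c$ in $\mathcal O\setminus\{\gamma\}$ with $\operatorname{lk}(c,\gamma)=0$. Then $b\mathcal C=\mathcal C'$. Closing up a homoclinic trajectory $h$ in a thin tube around $\gamma$ defines a functional $\operatorname{lk}(\cdot,h)$ on $\mathcal C$. These functionals are linearly independent. Indeed, (3.2) applies to them, and a small quadrilateral around a point of $h$ misses any finite set of other homoclinic trajectories.

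Fix $h$. By the claim, every subsequence of $b(h[\nu])$, with $\nu$ odd, has a further subsequence converging to some $h'_1+\dots+h'_r$. Then
$$e\operatorname{lk}(c,h)=\sum_i\operatorname{lk}(bc,h_i')\qquad(c\in\mathcal C).$$
Apply the same argument to $b^{-1}$ and each $h'_i$. This expresses $\operatorname{lk}(\cdot,h)$ as a sum of at least $r$ homoclinic functionals. Independence forces $r=1$, and shows that $h'=h'_1$ depends only on $h$. We obtain a bijection $h\mapsto h'$ of homoclinic trajectories with
$$b(h[\nu])=h'[\nu]\quad\text{for all large admissible odd }\nu.\tag{5.2}$$

### Step 2: relative position

Let $P$ be the period of the half-leaves at $p$. It is the same at $p'$, since $b$ preserves period and index. Put $T=f^P$ and $\Lambda=\lambda^P$.

Let $\mathcal H$ be the set of homoclinic trajectories $h$ for which $h[\nu]$ is defined when $\nu\equiv1 \pmod{|\gamma|}$, and write $h_k=h[kP+1]$. By (5.2), $\mathcal H$ corresponds to $\mathcal H'$, and $b(h_k)=h'_k$ for large even $k$.

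A *quadrant* is a pair $q=(U,S)$ consisting of an unstable and a stable half-leaf at $p$, parametrized by arclength. If $P=2|\gamma|$, we identify $q$ with the opposite quadrant $f^{|\gamma|}q$. Then $\mathcal H$ is the disjoint union of the sets $\mathcal H_q$ of trajectories meeting $U\cap f^{-1}S$.

If $h\in\mathcal H_q$ contains the point
$$U(\Lambda^\xi)=f^{-1}S(\Lambda^\eta),$$
we call $(\xi,\eta)$ *coordinates* of $h$. They are unique up to adding integer multiples of $(1,-1)$. Either coordinate modulo $\mathbb Z$ determines $h$. The coordinates are dense in $\mathbb R^2/\mathbb Z^2$, because long unstable arcs meet any given stable arc. For distinct $h,\tilde h\in\mathcal H_q$, put
$$m(h,\tilde h)=\lceil\tilde\xi-\xi\rceil+\lceil\tilde\eta-\eta\rceil.$$

*Claim. Let $h\in\mathcal H_q$ and $\tilde h\in\mathcal H$ be distinct. For all large $k,l$,*
$$\operatorname{lk}\Big(h_{k+1}-h_k-\tfrac P{|\gamma|}\gamma,\ \tilde h_l\Big)=\begin{cases}\pm1&\text{if }\tilde h\in\mathcal H_q\text{ and }l-k\ge m(h,\tilde h),\\0&\text{otherwise,}\end{cases}\tag{5.3}$$
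*with a sign depending only on $q$.*

Use a flat chart at $p$ in which $U,S$ are the positive axes and $T=\operatorname{diag}(\Lambda,\Lambda^{-1})$. Take it so small that $\tilde h$ meets a slightly larger chart only in the axes. Choose the coordinates of $h$ so that $(\Lambda^\xi,0)$ lies well inside the chart.

Solving the affine equation $T^kf(z)=z$ shows that $h_k$ contains a point
$$z_k=\big(\Lambda^{\xi+o(1)},\ \Lambda^{\eta-k+o(1)}\big).$$
Likewise, if $\tilde h\in\mathcal H_q$, the points of $\tilde h_l$ in the first quadrant of the chart are those of the form
$$\big(\Lambda^{\tilde\xi-i+o(1)},\ \Lambda^{\tilde\eta-l+i+o(1)}\big),\qquad i\in\mathbb Z.$$
They lie on one trajectory of the linear map $T$, so the errors are uniform in $i$. If $\tilde h\notin\mathcal H_q$, there are no points of $\tilde h_l$ in that quadrant.

Apply (3.2) with $x=p$, $y=z_k$, $v=T^{-1}z_{k+1}$ and $w=z_{k+1}$, using the exponents $P$ and $kP+1$ and straight arcs. Bend $\alpha$ slightly if it meets $\tilde h_l$. Up to relative errors $o(1)$, the quadrilateral $Q$ has vertices
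$$0,\quad(\Lambda^{\xi-1},\Lambda^{\eta-k}),\quad(\Lambda^{\xi},\Lambda^{\eta-k}),\quad(\Lambda^{\xi},\Lambda^{\eta-k-1}).$$
The map $T$ carries one of its sides at $0$ to the other. So, up to the same errors, $Q$ is a fundamental domain for $T$ on the union of the $T$-translates of the rectangle $(0,\Lambda^\xi)\times(0,\Lambda^{\eta-k})$.

For $\tilde h\in\mathcal H_q$, it follows that $Q$ contains exactly one point of $\tilde h_l$ if some integer $i$ satisfies
$$\tilde\xi-i<\xi,\qquad \tilde\eta-l+i<\eta-k,$$
and none otherwise. The errors do not matter, because $\tilde\xi-\xi$ and $\tilde\eta-\eta$ are not integers. Such an $i$ exists exactly when $l-k\ge m(h,\tilde h)$. This proves the claim.

Now sum (5.3). For large even integers $k\ll l\ll k^*$,
$$\Big|\operatorname{lk}\Big(h_{k^*}-h_k-\tfrac{(k^*-k)P}{|\gamma|}\gamma,\ \tilde h_l\Big)\Big|=\begin{cases}l-k+1-m(h,\tilde h)&\text{if }\tilde h\in\mathcal H_q,\\0&\text{otherwise.}\end{cases}$$
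The left side involves only orbits in $\mathcal O$, and it is preserved by $b$. Hence $h\mapsto h'$ maps each $\mathcal H_q$ onto some $\mathcal H'_{q'}$ and preserves $m$. Fix such a pair $q=(U,S)$ and $q'=(U',S')$.

### Step 3: the two orders

Choose one element $h^\circ\in\mathcal H_q$. Translate the coordinates on both sides so that it and its image are at $(0,0)$. Every other $h\in\mathcal H_q$ has unique coordinates $(\xi,\eta+d)$ with $(\xi,\eta)\in(0,1)^2$ and $d\in\mathbb Z$. In this notation,
$$m(h^\circ,h)=d+2,\qquad m(h,\tilde h)=\tilde d-d+\mathbf 1_{\tilde\xi>\xi}+\mathbf 1_{\tilde\eta>\eta}.$$
So the bijection preserves $d$. It also gives an isomorphism, for the product partial order, between two dense subsets of the open square. In neither subset do two points share a coordinate.

Such an isomorphism either preserves both coordinate orders or exchanges them. To see this, call an incomparable ordered pair $(u,v)$ *left* if $u$ has the smaller first coordinate, and *right* otherwise. Replacing one entry by a comparable point, while keeping the pair incomparable, does not change the type. It therefore does not change the type of the image pair either.

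Any two pairs from the dense subset that lie in a small neighborhood of a given left pair in the square are joined by such replacements. One passes through points slightly above and to the right of the corresponding entries. The space of left pairs in the square is connected, so the images of left pairs all have the same type. This proves the assertion.

Put $\tau=1$ if the orders are preserved, and $\tau=-1$ if they are exchanged. In the second case, replace $f'$ by its inverse until the end of Step 4; this exchanges $U'$ and $S'$.

By density, the two order isomorphisms extend to increasing homeomorphisms of $[0,1]$, and then to homeomorphisms of $\mathbb R$ commuting with integer translations. Put $V=f^{-1}S$ and $V'=(f')^{-1}S'$. We have obtained homeomorphisms of half-lines
$$g_U:U\to U',\qquad g_V:V\to V'$$
that conjugate $T$ to $T'$. They agree on $U\cap V$, where they define a bijection $g:U\cap V\to U'\cap V'$.

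### Step 4: extension to the surface

We show that $g$ is uniformly continuous. Given $\varepsilon>0$, there is a compact arc $V_0\subset V$ such that every arc of $U'$ of length at least $\varepsilon$ meets $g_V(V_0)$. This follows from the facts in §3 by applying a power of $T'$.

A sufficiently short arc of $U$ meets $V_0$ at most once. Its image under $g_U$ then meets $g_V(V_0)$ at most once, and so has length at most $2\varepsilon$. The same argument applies to short arcs of $V$.

Two nearby points of $U\cap V$ are joined by a staircase of short unstable and stable segments avoiding the special points. The number of segments is bounded in terms of the maximal number of prongs. By density, the segments can be taken in $U$ and $V$. This proves uniform continuity.

The same holds for $g^{-1}$, and $U\cap V$ is dense in $\Sigma$. So $g$ extends to a homeomorphism $\Sigma\to\Sigma'$. It restricts to $g_U$ and $g_V$, and it conjugates $T$ to $T'$. In particular,
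$$g(p)=p',\qquad g(f^{-1}p)=(f')^{-1}p'.$$

Since $U$ and $V$ are dense, $g$ carries the invariant foliations to the invariant foliations. By unique ergodicity it multiplies each transverse measure by a constant. Thus $g$ is affine and $\lambda=\lambda'$.

It follows that $g^{-1}f'gf^{-1}$ is an orientation-preserving isometry of $\Sigma$. It fixes $p$, so it is the identity by the choice of $p$. In terms of the original $f'$, we have $gfg^{-1}=(f')^\tau$.

### Step 5: the puncture

Let $\hat g$ be the induced homeomorphism of the closed mapping tori. It preserves flow lines, and reverses their direction if $\tau=-1$. For $h\in\mathcal H_q$ we have $g(h)=h'$. Hence $g(h_k)=h'_k=b(h_k)$ for large even $k$.

Fix $\delta\in\mathcal O\setminus\{\gamma\}$. Let $L$ consist of $\delta$, $g^{-1}(b\delta)$, and also $g^{-1}(\infty')$ if this differs from $\infty$. Then $\gamma\notin L$. Define a homomorphism on $H_1(Y\setminus L)$ by
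$$u(z)=\tau\operatorname{lk}(\hat gz,b\delta)-e\operatorname{lk}(z,\delta)-\kappa\operatorname{lk}(z,K)\,|\delta|.$$
By (5.1), it vanishes on $\gamma$ and on the orbits $h_k$ just considered. By Lemma 3.1(a), $u=0$.

Let $z$ be a small loop around $\infty$ in the fiber. It is a longitude of $K$, so $\operatorname{lk}(z,K)=0$ and $\operatorname{lk}(z,\delta)=\pm|\delta|$. The point $g(\infty)$ is fixed by $f'$, so it is not in $b\delta$. If $g(\infty)\ne\infty'$, then $gz$ bounds a small disc in $Y'\setminus b\delta$, and $u(z)\ne0$. Therefore $g(\infty)=\infty'$.

Finally, let $z$ be a small positive loop around a point of $\delta$. Then $u(z)=0$ reads $\tau\operatorname{lk}(gz,b\delta)=e$. So $g(\delta)=b\delta$ and $\deg g=e\tau$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Suppose a homeomorphism of $S^3$ carries $K$ to $K'$ as oriented knots. By uniqueness of the fibration, there is a diffeomorphism of exteriors that preserves the oriented fibers and sends $t$ to $\pm t$. Combine it with $\theta\mapsto\pm\theta$. The result preserves $d\theta\wedge dt+\beta$ for corresponding choices of monodromy, and changes the basis of the gluing torus by $\pm I\in SL_2(\mathbb Z)$. So the two symplectic manifolds are equivalent.

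Conversely, let $\Psi:X_K\to X_{K'}$ be an equivalence. The coefficient in (4.1) is positive, so $\Psi_*F=F'$ and the knots have the same genus. The only hyperbolic fibered knot of genus one is the figure-eight knot, which is invertible. We may therefore assume that the genus is at least two. Choose $d_0$ suitable for both knots.

*The bijection of orbits.* By Theorem 2.4 and Proposition 4.1, for each large $N$ we can isotope $\Psi$ to a diffeomorphism $\Psi_N$ with
$$\Psi_N(S^1\times\gamma)=S^1\times b_N\gamma\qquad(\gamma\in\mathcal O,\ |\gamma|\le N).$$
Here $b_N$ is a bijection of high orbits preserving periods and indices.

For fixed $\gamma$ and large $N$, (3.1) gives a balanced chain $c$ of other high orbits with $\operatorname{lk}(c,\gamma)\ne0$. By (4.2), the map induced by $\Psi_N$ on $H_1(S^1\times\gamma)$ sends $[S^1]$ to $e_N(\gamma)[S^1]$ for a sign $e_N(\gamma)$. Since it preserves the orientation of the torus, it also sends
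$$[\gamma]\longmapsto e_N(\gamma)\,[b_N\gamma]\pmod{[S^1]}.\tag{6.1}$$

There are finitely many orbits of each period. Passing to a diagonal subsequence of $N$, we may assume that $b_N\gamma$ and $e_N(\gamma)$ stabilize for every $\gamma$. This gives a bijection $b:\mathcal O\to\mathcal O'$ and signs $e(\gamma)$ with
$$\operatorname{lk}(bc,b\gamma)=e(\gamma)\operatorname{lk}(c,\gamma)$$
for all balanced $c$ in $\mathcal O\setminus\{\gamma\}$. Equivalently, there are rational numbers $\kappa(\gamma)$ with
$$\operatorname{lk}(b\delta,b\gamma)=e(\gamma)\operatorname{lk}(\delta,\gamma)+\kappa(\gamma)|\gamma||\delta|\qquad(\delta\ne\gamma).$$

*The sign is constant.* Symmetry of linking numbers gives
$$\big(e(\gamma)-e(\delta)\big)\operatorname{lk}(\gamma,\delta)=\big(\kappa(\delta)-\kappa(\gamma)\big)|\gamma||\delta|.$$
So $\kappa(\gamma)$ depends only on $e(\gamma)$. Suppose $e$ takes both values. Then there is a constant $\kappa_0$ with $\operatorname{lk}(\gamma,\delta)=\kappa_0|\gamma||\delta|$ whenever $e(\gamma)\ne e(\delta)$.

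Fix one such pair $\gamma,\delta$. Every other $\zeta\in\mathcal O$ satisfies
$$\operatorname{lk}(\zeta,\gamma)=\kappa_0|\zeta||\gamma|\quad\text{or}\quad\operatorname{lk}(\zeta,\delta)=\kappa_0|\zeta||\delta|.$$
But Lemma 3.1(b) provides orbits in $\mathcal O$ that violate both equations modulo a large prime. So $e$ and $\kappa$ are constant.

Theorem 5.1 now gives a conjugacy $g$ and a homeomorphism $\hat g:Y\to Y'$.

*The orientation of the knot.* We claim that $\deg g=e\tau$ equals $1$. Choose a set $L\subset\mathcal O$ of five orbits. Since $W$ is simply connected, van Kampen's theorem gives
$$\Gamma:=\pi_1\big(X_K\setminus(S^1\times L)\big)=\pi_1(E_K\setminus L)/\langle\!\langle\pi_1\partial E_K\rangle\!\rangle=\pi_1(S^3\setminus L)/\langle\!\langle K\rangle\!\rangle.$$
Let $G$ be the largest quotient of $\Gamma$ of exponent three and nilpotency class at most two. It is a finite characteristic quotient.

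The group $G$ is nonabelian. Indeed, a Wirtinger presentation shows that $\Gamma$ has a presentation with equally many generators and relations. Hence
$$\dim H^2(\Gamma;\mathbb F_3)\le r:=\dim H^1(\Gamma;\mathbb F_3),$$
and $r\ge4$. Since $\binom r2>r$, the cup product $\bigwedge^2H^1\to H^2$ has a nonzero kernel element. That element defines a nonabelian central extension of $\mathbb F_3^r$ by $\mathbb F_3$, of exponent three, to which $\Gamma\to\mathbb F_3^r$ lifts. The image of the lift is nonabelian.

By Lemma 3.1(b), applied to $G\times\mathbb Z/2$, finitely many orbits in $\mathcal O\setminus L$ represent all conjugacy classes of $G$. Take $N$ so large that $b_N$ and $e_N$ have stabilized on these orbits and on $L$.

Both $\Psi_N$ and $\hat g$ induce isomorphisms from $\Gamma$ to the corresponding group for $bL$. By (6.1), the automorphism $\hat g_*^{-1}(\Psi_N)_*$ sends every $x\in G$ to a conjugate of $x^{e\tau}$.

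If $e\tau=-1$, this automorphism acts by $-1$ on $G/[G,G]$. It then acts trivially on $[G,G]$, because commutators are bilinear. But it also inverts the central subgroup $[G,G]$, which is nontrivial of exponent three. This contradiction proves the claim.

Thus there is a homeomorphism of knot exteriors that preserves the orientation of the fiber, and hence of the longitude. By Gordon–Luecke [GL] it takes meridians to meridians. So it extends to a homeomorphism of $S^3$ carrying the oriented knot $K$ to $K'$. ∎

**Proof of Corollary B.** Kanenobu [Kan] constructed infinitely many distinct hyperbolic fibered knots of genus two with the same Alexander polynomial. By Theorem A they give infinitely many equivalence classes.

The group $H_2(X_K)$ is generated by the image of $H_2(W)$ and by the Seifert surface capped with the section. The intersection numbers of these classes do not depend on $K$, so the intersection lattices are identified.

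Under this identification, $c_1$ is given by (4.1). The Seiberg–Witten invariant is $(t-t^{-1})^{n-2}\Delta_K(t^2)$, where $t=\exp \mathrm{PD}(F)$ [FS1]. The class $[\omega_K]$ is independent of $K$ once we fix the form on $W$ and the area of the Seifert surface. By Freedman's theorem [Fre], the identifications are induced by homeomorphisms. ∎

**Proof of Corollary C.** On $S^1\times E_K$ we have $-\omega_K=d\theta\wedge d(-t)+(-\beta)$, which is the form associated with the reversed knot. Taking $\pi$ to be defined over $\mathbb R$, complex conjugation reverses the form on $W$. So $(X_K,-\omega_K)$ is the symplectic knot surgery manifold of the reversed knot, and Theorem A applies. ∎
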